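# Compact quotients of irreducible symmetric spaces: reduction to the space form problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which irreducible semisimple symmetric spaces admit compact Clifford–Klein forms, except for an explicit family of real pseudo-hyperbolic spaces $\mathbf H^{p,q}$. This reduces Kobayashi's conjecture on standard quotients, for irreducible symmetric spaces, to his space form conjecture. We also prove that $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$ have no compact quotients. The first case answers a question of Kassel, Morita and Tholozan.

## 1. Introduction

Let $G$ be a connected linear semisimple Lie group with an involution $\sigma$ and a commuting Cartan involution $\theta$. Let $H$ be the identity component of $G^\sigma$, and put $K=G^\theta$ and $K_H=K\cap H$. Write
$$\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak h\oplus\mathfrak q,\qquad \mathfrak p_h=\mathfrak p\cap\mathfrak h,\qquad \mathfrak p_q=\mathfrak p\cap\mathfrak q .$$
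The *associated* subalgebra is $\mathfrak h^a=\mathfrak k_H\oplus\mathfrak p_q$. The normal bundle of $X=K/K_H$ in $G/H$ is $N=K\times_{K_H}\mathfrak p_q$. We write $\mathbf H^{p,q}$ for the space with pair $(\mathfrak{so}(p,q+1),\mathfrak{so}(p,q))$. Our $\mathfrak{sp}(n,\mathbb R)$ and $\mathfrak{sp}(n,\mathbb C)$ have rank $n$.

A *compact quotient* (compact Clifford–Klein form) of $G/H$ is a quotient by a discrete subgroup $\Gamma\subset G$ acting properly and cocompactly. Its existence depends only on $(\mathfrak g,\mathfrak h)$, and by Selberg's lemma we may take $\Gamma$ torsion-free. The quotient is *standard* if $\Gamma$ lies in a reductive subgroup acting properly. Kobayashi conjectured that a space with a compact quotient has a standard one (see [KMT, Conj. 1.2]).

### Previous results

If $G/H$ is noncompact and $\operatorname{rank}_{\mathbb R}\mathfrak h=\operatorname{rank}_{\mathbb R}\mathfrak g$, there is no compact quotient. This is the Calabi–Markus phenomenon [Ko].

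Morita [Mo] classified the symmetric pairs excluded by his cohomological obstruction. Besides trivial pairs and group manifolds, it leaves three classes:

- (B-3): all pairs $(\mathfrak l_{\mathbb C},\mathfrak l)$;
- (B-4): all pairs with $\operatorname{rank}\mathfrak h=\operatorname{rank}\mathfrak k_H$;
- (B-5): four types of complex pairs.

Further cases were excluded by Kobayashi, Benoist, Okuda, Tholozan, Morita and Kassel–Tholozan; see [Mo, KT, KMT] for references.

The strongest results I know are due to Kassel, Morita and Tholozan [KMT, Thms. 1.3, 1.4, 1.6]. Put $\nu(q)=\lfloor q/2\rfloor$ if $q\equiv0,6,7 \pmod 8$, and $\nu(q)=\lfloor q/2\rfloor+1$ otherwise.

**(K1)** If $G/H$ has a compact quotient, the sphere bundle of $N$ is fibre-homotopically trivial.

**(K2)** For $p\ge q\ge1$, the following pairs and their associated pairs have no compact quotient:

- $(\mathfrak{so}(p+q,\mathbb C),\mathfrak{so}(p,q))$ with $(p,q)\ne(1,1),(3,1),(7,1)$;
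- $(\mathfrak{so}^*(2p+2q),\mathfrak u(p,q))$ with $(p,q)\ne(1,1),(3,1)$;
- $(\mathfrak{sp}(p+q,\mathbb R),\mathfrak u(p,q))$ with $(p,q)\ne(3,1)$;
- $(\mathfrak{sl}(2p,\mathbb C),\mathfrak{sp}(p,\mathbb C))$ with $p\ge2$;
- $(\mathfrak{so}(2p,2q),\mathfrak u(p,q))$ and $(\mathfrak{su}(2p,2q),\mathfrak{sp}(p,q))$ with $q\ge2$.

**(K3)** For $p,q,q'\ge1$, if $\mathrm O(p,q+q')/(\mathrm O(p,q)\times \mathrm O(q'))$ has a compact quotient, then $2^{\nu(\max(q,q'))}$ divides $p$. There are similar divisibility conditions over $\mathbb C$ and $\mathbb H$. For $\mathrm U(p,2)/(\mathrm U(p,1)\times\mathrm U(1))$ the condition is that $p$ be even.

Over each of $\mathbb R,\mathbb C,\mathbb H$, and for each $(q,q')$, (K3) allows infinitely many $p$.

### New results

**Main Theorem.** *Let $(\mathfrak g,\mathfrak h)$ be an irreducible symmetric pair. Assume that it is not the pair of $\mathbf H^{p,q}$ with*
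$$(q=2\ \text{ or }\ q\ge4),\qquad p\ge q+3,\qquad 2^{\nu(q)}\mid p. \tag{$*$}$$
*Then $G/H$ has a compact quotient if and only if $\mathfrak h=\mathfrak g$, or $H$ is compact, or $(\mathfrak g,\mathfrak h)\cong(\mathfrak l\oplus\mathfrak l,\Delta\mathfrak l)$, or the pair is isomorphic to one in the following table.*

| $\mathfrak g$ | $\mathfrak h$ |
|---|---|
| $\mathfrak{so}(2n,2)$, $n\ge2$ | $\mathfrak{so}(2n,1)$ or $\mathfrak u(n,1)$ |
| $\mathfrak{su}(2n,2)$, $n\ge1$ | $\mathfrak s(\mathfrak u(2n,1)\oplus\mathfrak u(1))$ or $\mathfrak{sp}(n,1)$ |
| $\mathfrak{so}(4n,4)$, $n\ge1$ | $\mathfrak{so}(4n,3)$ |
| $\mathfrak{so}(8,8)$ | $\mathfrak{so}(8,7)$ |
| $\mathfrak{so}(4,n)$, $n=3,4$ | $\mathfrak{so}(4,1)\oplus\mathfrak{so}(n-1)$ |
| $\mathfrak{so}(8,\mathbb C)$ | $\mathfrak{so}(7,\mathbb C)$ or $\mathfrak{so}(7,1)$ |

All these spaces have standard compact quotients, by Borel's theorem and [KY, Cor. 3.3.7]. The new part is "only if". It proves Kobayashi's conjecture for every irreducible symmetric space outside $(*)$. In Morita's list it decides all of (B-3) and (B-5), and all of (B-4) except $(*)$.

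The proof rests on four new theorems.

**Theorem A.** *If $H$ is noncompact and $\operatorname{rank}_{\mathbb R}\mathfrak h^a=\operatorname{rank}_{\mathbb R}\mathfrak g$, then $G/H$ has no compact quotient.*

**Theorem B.** *If $G/H$ has a compact quotient, then the rational Pontryagin classes of $N$ vanish.*

**Theorem C.** *If $p\ge n\ge3$ and $\mathrm{SO}_0(p,n)/(\mathrm{SO}_0(p,1)\times\mathrm{SO}(n-1))$ has a compact quotient, then $p\le4$.*

**Theorem D.** *For $q\ge1$, the space $\mathbf H^{q+2,q}$ has no compact quotient.*

Theorem A excludes, for example, $E_{6(2)}/\mathrm{Sp}(3,1)$ and the pair $(\mathfrak{sp}(4,\mathbb R),\mathfrak u(3,1))$ omitted from (K2). Theorem B excludes the complex pseudo-hyperbolic spaces $\mathbf H^{p,q}_{\mathbb C}$ with $q\ge2$ and the quaternionic ones with $q\ge1$, for every $p\ge1$. It does not follow from (K1), since Pontryagin classes are not fibre-homotopy invariants.

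Theorem D is new for $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$. It answers [KMT, Question 1.15]. It also disproves [KMT, Conj. 1.14], which goes back to Kobayashi and Yoshino and predicts compact quotients of $\mathbf H^{p,q}$ whenever $2^{\nu(q)}\mid p$.

For the *tangential* spaces $(K\ltimes\mathfrak p)/(K_H\ltimes\mathfrak p_h)$ the existence problem is one of linear algebra. There, analogues of Theorems A and B are due to Kobayashi and Yoshino, and Tojo [To] applied them to Berger's list. Parts of Section 7 parallel his computations.

**Scope.** The family $(*)$ remains open. Morita's obstruction also applies to locally modelled manifolds that are not quotients of $G/H$. Our proofs use a proper action and make no claim about such manifolds.

## 2. A coarse transversal

In Sections 2–6, $\Gamma$ is torsion-free and acts properly and cocompactly on $G/H$.

Let $Z=G/K$, with base point $o$, and let $Y=Ho=\exp(\mathfrak p_h)o$. Call the translates $gY$ *leaves*. For $W\subset Z$, let $W^R$ be its closed $R$-neighbourhood.

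**Lemma 1.** *There is a continuous $\Gamma$-equivariant map $s:G/H\to Z$ with $s(gH)\in gY$. Its image $W$ is closed and $\Gamma$-cocompact. For each $R\ge0$ there is $\rho(R)$ such that*
$$\operatorname{diam}(gY\cap W^R)<\rho(R)\qquad\text{for all }g\in G.$$

*Proof.* The bundle $\Gamma\backslash G/K_H\to\Gamma\backslash G/H$ has contractible fibre $Y$, so it has a section. Lift the section and compose with $G/K_H\to Z$ to obtain $s$. The image is the $\Gamma$-orbit of a compact set, hence closed.

The preimage of $W^R$ in $G$ is $\Gamma C$ with $C$ compact. Suppose $gh_i=\gamma_ic_i$ for $i=1,2$, with $h_i\in H$, $\gamma_i\in\Gamma$ and $c_i\in C$. Then $\gamma_1^{-1}\gamma_2$ lies in $\Gamma\cap CHC^{-1}$, which is finite by properness. So $h_1^{-1}h_2$ lies in a compact set independent of $g$. ∎

The submanifold $\exp(\mathfrak p_q)o$ is totally geodesic. Its normal exponential map gives a diffeomorphism
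$$\mathfrak p_q\times\mathfrak p_h\to Z,\qquad (v,e)\mapsto\exp(v)\exp(e)o. \tag{1}$$
Let $\pi:Z\to\mathfrak p_q$ be the first coordinate. Its fibres $\exp(v)Y$ are leaves. It is the nearest-point projection to $\exp(\mathfrak p_q)o$ followed by the logarithm. Since $Z$ has nonpositive curvature, $\pi$ is $1$-Lipschitz.

## 3. Proof of Theorem A

We construct a sphere that links $W$ and then contract it in the complement of $W$.

Put $r=\rho(1)$. Since $Y$ is unbounded, Lemma 1 shows that no $W^R$ contains $Y$. So we can choose $z\in Z$ with $T=d(z,W)>r^2/2$.

Conjugating $\Gamma$, we may assume that $o$ is a point of $W$ nearest to $z$. The rank hypothesis says that $\mathfrak p_q$ contains a maximal abelian subspace of $\mathfrak p$. After a further conjugation by $K$, we therefore have $z=\exp(Tu)o$ for a unit vector $u\in\mathfrak p_q$.

Let $S$ be the unit sphere of $\mathfrak p_h$. For $e\in S$, let $\xi(e)\in\partial_\infty Z$ be the endpoint of the ray $\tau\mapsto\exp(\tau e)o$. For $0\le t\le T$, let $\Phi_t(e)$ be the point at distance $r$ from $o$ on the ray from $o$ to $\exp(tu)\xi(e)$. This defines a homotopy of maps $S\to Z$.

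*The homotopy avoids $W^1$.* The stabilizer of $\xi(e)$ is parabolic, so $G\xi(e)=K\xi(e)$. Hence the ray defining $\Phi_t(e)$ lies in a leaf $kY$ with $k\in K$. This leaf contains $o\in W$. By the choice of $r$, we get $\Phi_t(e)\notin W^1$.

*The map $\Phi_0$ is not null-homotopic in $Z\setminus W$.* In the coordinates (1), write $s(\exp(v)H)=(v,\varphi(v))$. The map $\varphi$ is continuous, and $|\varphi(0)|<r$ by Lemma 1. The map $(v,e)\mapsto e-\varphi(v)$ sends $Z\setminus W$ into $\mathfrak p_h\setminus\{0\}$. Its composite with $\Phi_0$ is $e\mapsto re-\varphi(0)$, which is a homotopy equivalence $S\to\mathfrak p_h\setminus\{0\}$.

*The map $\Phi_T$ is null-homotopic in $Z\setminus W$.* Fix $e\in S$. Let $x_\tau$ be the unit-speed ray from $o$ to $\exp(Tu)\xi(e)$, and let $b$ be its Busemann function. Thus $\dot x_\tau=-\nabla b$ and $b(x_\tau)=b(o)-\tau$.

At $z$, the gradient of $b$ is tangent to $\exp(Tu)Y$, so it is orthogonal to the geodesic $[o,z]$. Convexity of $b$ gives $b(z)\le b(o)$. Convexity along $[x_\tau,z]$ then gives
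$$\frac12\frac{d}{d\tau}d(x_\tau,z)^2=\langle\nabla b(x_\tau),\exp_{x_\tau}^{-1}z\rangle\le b(z)-b(x_\tau)\le\tau .$$
Integrating from $0$ to $r$,
$$d(\Phi_T(e),z)^2\le T^2+r^2<(T+1)^2.$$

Consider the segment $[\Phi_T(e),z]$. Its points within distance $1$ of $\Phi_T(e)$ avoid $W$, because $\Phi_T(e)\notin W^1$. Its other points are at distance less than $T$ from $z$, so they also avoid $W$. These segments contract $\Phi_T$ to $z$ in $Z\setminus W$.

The three assertions contradict one another. ∎

## 4. Proof of Theorem B

We show that the comparison of fibres of $N$ behind (K1) can be made with bounded control. The use of controlled topology to compare tangent bundles follows an idea of Ferry and Weinberger [FW].

Let $\beta$ be an open cover of a manifold $M$. A proper map $f:M'\to M$ is a *$\beta$-equivalence* if there are a proper map $f':M\to M'$ and homotopies $ff'\simeq\mathrm{id}$, $f'f\simeq\mathrm{id}$ with the following property. Every track of the first homotopy, and the image under $f$ of every track of the second, lies in a member of $\beta$.

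We use two classical theorems.

- **Chapman–Ferry [CF].** Let $M$ be a manifold without boundary of dimension at least $5$, and let $\alpha$ be an open cover. There is an open cover $\beta$ such that every $\beta$-equivalence to $M$, from a boundaryless manifold of the same dimension, is $\alpha$-close to a homeomorphism. For $\alpha$ fine enough, the two maps are homotopic.
- **Novikov [No].** Homeomorphisms of smooth manifolds preserve rational Pontryagin classes.

For $x=kK_H\in X$, identify $N_x$ with $\operatorname{Ad}(k)\mathfrak p_q$ and put
$$\pi_x(z)=\operatorname{Ad}(k)\,\pi(k^{-1}z),\qquad s_x(v)=s(\exp(v)kH).$$
The maps $\pi_x:Z\to N_x$ and $s_x:N_x\to W$ are well defined and jointly continuous. Each $\pi_x$ is $1$-Lipschitz, its fibres are leaves, and $\pi_xs_x=\mathrm{id}$. Lemma 1 gives
$$d(s_x\pi_xz,z)\le\rho(R)\qquad(z\in W^R). \tag{2}$$

Write $s_0$ for $s_x$ at the base point of $X$, where $\pi_x=\pi$. Define maps over $X$ by
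$$f:N\to X\times\mathfrak p_q,\qquad f(x,v)=(x,\pi s_xv),$$
$$f':X\times\mathfrak p_q\to N,\qquad f'(x,w)=(x,\pi_xs_0w).$$

If $\pi s_xv$ is bounded, so is $s_0\pi s_xv$. By (2), so is $s_xv$, and hence so is $v=\pi_xs_xv$. Thus $f$ is proper. The same argument applies to $f'$.

By (2), $ff'$ moves points of $\mathfrak p_q$ by at most $\rho(0)$. We join it to the identity by the straight-line homotopy.

Next, let $c_t$ be the geodesic from $s_xv$ to $s_0\pi s_xv$. Its length is at most $\rho(0)$. Then $h_t(x,v)=(x,\pi_xc_t)$ is a homotopy from the identity to $f'f$, and (2) gives
$$|\pi s_x\pi_xc_t-\pi s_xv|\le\rho(\rho(0))+\rho(0).$$
So there is $R$ such that every track of either homotopy, measured in $X\times\mathfrak p_q$, lies in a single fibre and has diameter at most $R$.

Now let $\beta$ be any open cover of $X\times\mathfrak p_q$. Since $X$ is compact, there is a nonincreasing function $\delta>0$ such that each set $\{x\}\times B(u,\delta(|u|))$ lies in a member of $\beta$. Choose a continuous nondecreasing function $\lambda\ge R$ with $\lambda(t)>R/\delta(t+1)$. The homeomorphism $\Psi(u)=\lambda(|u|)u$ of $\mathfrak p_q$ satisfies
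$$|\Psi(u)-\Psi(u')|\ge\lambda(\min(|u|,|u'|))\,|u-u'|.$$
If the left side is at most $R$, this gives first $|u-u'|\le1$ and then $|u-u'|<\delta(|u|)$. Hence $(\mathrm{id}\times\Psi^{-1})\circ f$ is a $\beta$-equivalence over $X$.

We may assume that the total dimension is at least $5$, by pulling everything back to $X\times S^5$. By Chapman–Ferry, there is a homeomorphism $N\to X\times\mathfrak p_q$ homotopic to a map over $X$. By Novikov, the total rational Pontryagin classes satisfy $p(TX)\,p(N)=p(TX)$. Therefore $p(N)=1$. ∎

## 5. Proof of Theorem C

We attach to $\Gamma$ a system of isotropic planes and then count dimensions. The model is the split Cayley hexagon of $G_{2(2)}\subset\mathrm{SO}_0(4,3)$.

### 5.1. Notation

Let $V=\mathbb R^{p,n}$, with $p$ positive and $n$ negative directions. Then $Z$ is the space of negative definite $n$-planes. Each $P\in Z$ defines a Euclidean norm $|\cdot|_P$, by reversing the sign of the form on $P$.

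Given $P,P'\in Z$, there are *adapted* orthonormal vectors $e_i\in P$, $f_i\in P^\perp$ and numbers $\mu_1\ge\dots\ge\mu_n\ge0$ with
$$P'=\operatorname{span}\{\cosh(\mu_i)e_i+\sinh(\mu_i)f_i:1\le i\le n\}.$$
Passing from $|\cdot|_P$ to $|\cdot|_{P'}$ multiplies the length of $f_i\pm e_i$ by $e^{\mp\mu_i}$ and leaves the orthogonal complement of these vectors unchanged.

In this section we use the metric $d=\mu_1$, which is bi-Lipschitz to the Riemannian one. Each $\mu_i(P,P')$ is symmetric, and is $1$-Lipschitz in each variable.

The leaves are the sets of all $P$ containing a given negative $(n-1)$-plane. Lemma 1 gives two properties.

- **(W1)** Every negative $(n-1)$-plane lies in some $P\in W$.
- **(W2)** For $P,P'\in W$, a bound on $\mu_2(P,P')$ gives a bound on $d(P,P')$.

For (W2), replace $\mu_2,\dots,\mu_n$ by $0$ in the formula for $P'$. The resulting point is within $\mu_2$ of $P'$ and lies on a leaf through $P$.

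Fix $P_*\in Z$. Call a sequence $P_j$ *admissible* if $\mu_2(P_*,P_j)\to\infty$ and $\mu_3(P_*,P_j)$ is bounded. For such a sequence, write $P_j\to\ell$ if the isotropic planes $\operatorname{span}(e_1+f_1,e_2+f_2)$ of the pairs $(P_*,P_j)$ converge to $\ell$.

Equivalently, every $x\in\ell$ is a limit of vectors $x_j$ with $|x_j|_{P_j}\to0$. In that case every limit of such vectors lies in $\ell$. So this convergence is independent of $P_*$ and is unaffected by bounded perturbations of the $P_j$.

For a negative $(n-2)$-plane $U$, put $W_U=\{P\in W:P\supset U\}$. We regard it as a subset of the symmetric space of $U^\perp\cong\mathbb R^{p,2}$. By (W2), every sequence going to infinity in $W_U$ is admissible. Let $\Lambda_U$ be the set of limit planes of such sequences. These planes lie in $U^\perp$.

### 5.2. The limit planes

**Lemma 2.** *(a) Every nonzero null vector of $U^\perp$ lies in exactly one $\ell\in\Lambda_U$.*

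*(b) There are $C,c>0$, independent of $U$, with the following property. For $\ell\in\Lambda_U$ and $P_0\in W_U$, there is a sequence $P_j\in W_U$ with $d(P_0,P_j)\le Cj$ and*
$$|x|_{P_j}\le Ce^{-cj}|x|_{P_0}\quad(x\in\ell),\qquad |x|_{P_j}\le C|x|_{P_0}\quad(x\in\ell^\perp).$$

*Proof.* We first prove for $W_U$ a version of the sharpness theorem of [KT]. For negative planes $Q,Q'$ in $U^\perp$,
$$\cosh\mu_2(Q,Q')=\min\{|\operatorname{pr}_Qy|_Q: y\in Q',\ \langle y,y\rangle=-1\}.$$
Let $P,P'\in W_U$ with $\mu_2(P,P')\ge1$. In adapted vectors, put $y=\cosh(1)e_2+\sinh(1)f_2$. By (W1), some $P''\in W_U$ contains $y$. The formula gives
$$\mu_2(P,P'')\le1,\qquad \mu_2(P'',P')\le\mu_2(P,P')-1.$$
Iterate this and use (W2). Any $P,P'\in W_U$ are then joined by a chain in $W_U$ with at most $\mu_2(P,P')+1$ steps, each of length at most a constant $D$. In particular, $d\le D(\mu_2+1)$ on $W_U$.

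Take a maximal $1$-separated subset of $W_U$ containing $P_0$, and join points at distance at most $D+2$. The resulting locally finite graph is quasi-isometrically embedded. It is also coarsely uniformly regular for the simple root $\mu_2$ of $\mathrm O(p,2)$. All constants are independent of $U$ and $P_0$. The flag manifold for this root is the space of isotropic planes.

For such an embedding, Kapovich, Leeb and Porti [KLP, Thms. 1.3, 1.4] prove the following.

- The graph is Gromov hyperbolic.
- The embedding extends continuously to its boundary, and distinct boundary points go to opposite flags.
- Each geodesic ray stays uniformly close to the Weyl cone from its origin to its limit flag.

Thus distinct planes of $\Lambda_U$ meet only in $0$.

The Weyl cone from $P_0$ to $\ell$ consists of the $Q\supset U$ for which $(P_0,Q)$ has adapted vectors with $\ell=\operatorname{span}(e_1+f_1,e_2+f_2)$. For these $Q$ we have $|x|_Q\le e^{-\mu_2(P_0,Q)}|x|_{P_0}$ on $\ell$, and $|x|_Q\le|x|_{P_0}$ on $\ell^\perp$. So a geodesic ray of the graph from $P_0$ to $\ell$ proves (b).

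It remains to prove existence in (a). After scaling, write the null vector as $v=e+f$ with unit vectors $e\in P_0$ and $f\in P_0^\perp$. By (W1), choose $P_t\in W_U$ containing $y_t=\cosh(t)e+\sinh(t)f$. Then $y_t/\cosh t\to v$, while $|y_t/\cosh t|_{P_t}\to0$. So $P_t$ goes to infinity, and any limit plane contains $v$. ∎

Let $\mathcal L=\bigcup_U\Lambda_U$. This set of isotropic planes is $\Gamma$-invariant.

**Lemma 3.** *If $\ell\in\mathcal L$ and $U'\subset\ell^\perp$ is a negative $(n-2)$-plane, then $\ell\in\Lambda_{U'}$. Moreover, $\mathcal L$ is closed.*

*Proof.* Take $P_j\to\ell$ as in Lemma 2(b). A fixed orthonormal basis of $U'$ has bounded $P_j$-norm. Orthonormal frames of bounded $P_*$-norm form a compact set, and $G$ is transitive on $Z$. Hence $P_j$ is at bounded distance from some $Q_j\in Z$ containing $U'$.

Choose an $(n-1)$-plane between $U'$ and $Q_j$, and a point $P'_j\in W$ containing it. By Lemma 1, $d(Q_j,P'_j)$ is bounded. So $P'_j\to\ell$, and $\ell\in\Lambda_{U'}$.

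Now let $\ell_k\in\mathcal L$ converge to $\ell$, and fix $P_0\in W$. For any isotropic plane $\ell'$, the space $P_0\cap\ell'^\perp$ has dimension exactly $n-2$, because $\ell'^\perp/\ell'\cong\mathbb R^{p-2,n-2}$. So $U_k=P_0\cap\ell_k^\perp$ converges to $U=P_0\cap\ell^\perp$.

By the first part, $\ell_k\in\Lambda_{U_k}$. Apply Lemma 2(b) to each $\ell_k$, starting at $P_0$, and take a diagonal limit. This gives $P_j\in W_U$ with $|x|_{P_j}\le Ce^{-cj}|x|_{P_0}$ on $\ell$. Thus $\ell\in\Lambda_U$. ∎

**Lemma 4.** *For each nonzero null vector $v$, the union $A_v$ of the planes of $\mathcal L$ through $v$ is an isotropic $n$-plane. The map $v\mapsto A_v$ is continuous and $\Gamma$-equivariant. For nonzero null vectors $v,w$,*
$$w\in A_v\iff v\in A_w. \tag{3}$$

*Proof.* Suppose that $\operatorname{span}(v,w)$ and $\operatorname{span}(v,w')$ lie in $\mathcal L$ and that $\langle w,w'\rangle\ne0$. Then $\operatorname{span}(w,w')^\perp\cong\mathbb R^{p-1,n-1}$ contains the null vector $v$. It therefore contains a negative $(n-2)$-plane $U$ orthogonal to $v$. By Lemma 3 both planes lie in $\Lambda_U$, contradicting Lemma 2(a).

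So the planes of $\mathcal L$ through $v$ are mutually orthogonal. They lie in some isotropic $n$-plane $A\ni v$.

Let $\ell$ be any plane with $v\in\ell\subset A$, and choose a negative $(n-2)$-plane $U\subset\ell^\perp$. The space $A\cap U^\perp$ is isotropic in $\mathbb R^{p,2}$, so it equals $\ell$. The plane of $\Lambda_U$ through $v$ lies in $A\cap U^\perp$, so it is $\ell$. Hence $A_v=A$.

Equivariance and (3) follow from the definition. If $v_k\to v$, any limit of the $A_{v_k}$ lies in $A_v$ because $\mathcal L$ is closed. It equals $A_v$ by dimension. ∎

### 5.3. The dimension count

Since $W$ contains an admissible sequence and is $\Gamma$-cocompact, some sequence $\gamma_jP_*$ with $\gamma_j\in\Gamma$ is admissible. Use the Cartan decomposition and pass to a subsequence. We obtain $\gamma_j=g_ja_jh_j$, with $g_j\to g$ and $h_j\to h$ in $\mathrm O(p,n)$, where the $a_j$ preserve a fixed decomposition
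$$V=\ell_+\oplus V_0\oplus\ell_-.$$
Here $\ell_\pm$ are dual isotropic planes, $V_0=(\ell_+\oplus\ell_-)^\perp\cong\mathbb R^{p-2,n-2}$, and
$$a_j|_{V_0}=\mathrm{id},\qquad a_j^{-1}|_{\ell_+}\to0,\qquad a_j|_{\ell_-}\to0.$$
Fix $0\ne w\in\ell_-$, and let $I$ be the isotropic $n$-plane $hA_{h^{-1}w}$.

**Claim.** *Let $y_0\in V_0\setminus I$ be null, let $z\in\ell_+$, and put $y=g(y_0+z)$. Then $A_y\cap g\ell_+\ne0$.*

Suppose not, so that $B=g^{-1}A_y$ meets $\ell_+$ trivially. Since $B$ is maximal isotropic, every null vector of $B^\perp$ lies in $B$. Hence $B^\perp\cap\ell_+=0$, and the projection $B\to\ell_-$ is onto.

Put $y_j=g_j(y_0+z)$ and $B_j=g_j^{-1}A_{y_j}$. Then $B_j\to B$. So there are $b_j\in B_j$ with $\ell_-$-component $a_jw$ and with $b_j\to0$. It follows that $a_j^{-1}b_j\to w$.

On the other hand,
$$\gamma_j^{-1}y_j=h_j^{-1}(y_0+a_j^{-1}z)\to h^{-1}y_0,\qquad A_{\gamma_j^{-1}y_j}=h_j^{-1}a_j^{-1}B_j.$$
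By continuity, $h^{-1}w\in A_{h^{-1}y_0}$. By (3), $y_0\in I$. This contradiction proves the claim.

Now assume $p\ge4$, and choose a basis $v_0,v_1$ of $g\ell_+$. Since $n\ge3$, the space $V_0$ is indefinite. The vectors $g(y_0+z)$, with $y_0\in V_0$ nonzero and null and $z\in\ell_+$, form a manifold of dimension $p+n-3$.

Remove the vectors with $y_0\in I$ and the vectors in $A_{v_0}$. Each removed set is closed and lies in an isotropic subspace, so it has dimension at most $n$. What remains is a nonempty manifold $\mathcal M$ of dimension $p+n-3$.

For $y\in\mathcal M$, the space $A_y\cap g\ell_+$ is nonzero by the claim. By (3), it does not contain $v_0$. So it is a line, spanned by $v_1+t(y)v_0$ for a unique real $t(y)$. The function $t$ is continuous because $y\mapsto A_y$ is.

Consider the continuous map
$$\mathcal M\to\mathbb R\times P_*,\qquad y\mapsto(t(y),\operatorname{pr}_{P_*}y).$$
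It is injective. Indeed, (3) gives $y\in A_{v_1+t(y)v_0}$, and $\operatorname{pr}_{P_*}$ is injective on every isotropic subspace. Invariance of domain gives $p+n-3\le n+1$, that is, $p\le4$. ∎

## 6. Proof of Theorem D

For odd $q$ the result follows from (K3). So let $n=q+1\ge3$ be odd, and put $V=\mathbb R^{n+1,n}$. We show that one series both diverges and converges.

Fix $P_0\in Z$. In the notation of §5.1, write
$$|\cdot|=|\cdot|_{P_0},\qquad \mu_i(\gamma)=\mu_i(P_0,\gamma P_0),\qquad \Delta(\gamma)=e^{-\mu_1(\gamma)-\dots-\mu_n(\gamma)}.$$
For each $\gamma$, use coordinates $(x^+,x_0,x^-)\in\mathbb R^n\times\mathbb R\times\mathbb R^n$, where $x_i^\pm$ is the coordinate along $(f_i\pm e_i)/\sqrt2$. With $e^\mu=\operatorname{diag}(e^{\mu_i(\gamma)})$, we have
$$\langle x,x\rangle=x_0^2+2x^+\!\cdot x^-,\qquad |\gamma^{-1}x|^2=|e^{-\mu}x^+|^2+x_0^2+|e^{\mu}x^-|^2. \tag{4}$$
Put $\eta(\gamma)=\operatorname{span}\{e_i+f_i\}$, so that $\eta(\gamma)^\perp=\{x^-=0\}$.

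By Kassel–Tholozan [KT, Thms. 1.5, 1.11], $\Gamma$ is word hyperbolic and Anosov for the root $\mu_n$. Together with [KLP, Thm. 1.4], this gives the following facts, where $|\gamma|_\Gamma$ denotes word length.

- There are $c,c'>0$ with $\mu_n(\gamma)\ge c|\gamma|_\Gamma-c'$.
- There is a map $\xi$ from $\partial\Gamma$ to isotropic $n$-planes such that $\eta(\gamma_j)\to\xi(z)$ whenever $\gamma_j\to z$.
- For $z\ne z'$, we have $\xi(z)\cap\xi(z')^\perp=0$.

**Step 1: the series $\sum_\gamma e^{-(n-1)\mu_n(\gamma)}\Delta(\gamma)$ diverges.**

The group $\Gamma$ acts cocompactly on $\mathcal H=\{y:\langle y,y\rangle=-1\}$. In polar coordinates, the invariant measure on $\mathcal H$ has radial part $\sinh^nt\cosh^{n-1}t\,dt$, and $|y|\asymp e^t$. So $\int_{\mathcal H}|y|^{1-2n}dy=\infty$.

Choose a compact set $C\subset\mathcal H$, invariant under $\mathrm O(n+1)\times\mathrm O(n)$, with $\Gamma C=\mathcal H$. Then
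$$\sum_\gamma\int_C|\gamma^{-1}y|^{1-2n}dy=\infty.$$
By (4), $y\mapsto y^-$ is a submersion $\mathcal H\to\mathbb R^n\setminus\{0\}$. It sends the measure on $C$ to a measure with bounded density supported in a compact annulus. By the invariance of $C$, this measure does not depend on $\gamma$. Hence
$$\int_C|\gamma^{-1}y|^{1-2n}dy\ \lesssim\ \int_{S^{n-1}}|e^\mu\omega|^{1-2n}d\omega\ \le\ e^{-(n-1)\mu_n(\gamma)}\int_{S^{n-1}}|e^\mu\omega|^{-n}d\omega.$$
The last integral is $n$ times the volume of the ellipsoid $\{|e^\mu x|\le1\}$. It is therefore a constant multiple of $\Delta(\gamma)$. This proves Step 1.

**Step 2: the sums $\sum_{|\gamma|_\Gamma=k}\Delta(\gamma)$ are bounded independently of $k$.**

Put
$$O_\gamma=\{x:\langle x,x\rangle=1,\ |x|\le2,\ |\gamma^{-1}x|\le2\}.$$
These sets lie in a fixed compact part of the quadric $\langle x,x\rangle=1$. By (4), $O_\gamma$ contains all points of this quadric with $|x_i^+|\le1/(2n)$ and $|x_i^-|\le e^{-\mu_i}/(2n)$ for every $i$. So $\operatorname{vol}O_\gamma\gtrsim\Delta(\gamma)$. It suffices to show that the $O_\gamma$ with $|\gamma|_\Gamma=k$ overlap with uniformly bounded multiplicity.

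Suppose not. Then there are points $x_j$ and elements $\gamma_{j,1},\gamma_{j,2},\gamma_{j,3}$ such that:

- the three elements have equal word length;
- their pairwise distances tend to infinity;
- $x_j\in O_{\gamma_{j,i}}$ for $i=1,2,3$.

If $\gamma$ and $\gamma'$ have equal length, the Gromov product $(\gamma'|1)_\gamma$ equals $d_\Gamma(\gamma,\gamma')/2$. Hyperbolicity therefore gives $(\gamma_{j,2}|\gamma_{j,3})_{\gamma_{j,1}}\to\infty$, and likewise at the other two vertices.

Let $c_j\in\Gamma$ be within bounded distance of all three sides of a geodesic triangle with these vertices. Its distance to each vertex tends to infinity. After passing to a subsequence, the elements $c_j^{-1}\gamma_{j,i}$ converge to three distinct points $z_i\in\partial\Gamma$. Write $\xi_i=\xi(z_i)$.

Put $u_j=c_j^{-1}x_j/|c_j^{-1}x_j|$. Since $|c_j^{-1}x_j|\ge1$, we have $|(c_j^{-1}\gamma_{j,i})^{-1}u_j|\le2$. By (4), any limit $u$ of the $u_j$ is a nonzero vector orthogonal to $\xi_1$, $\xi_2$ and $\xi_3$.

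It follows that $\xi_3\subset u^\perp=\xi_1\oplus\xi_2$. By transversality, $\xi_3$ is the graph of an invertible map $\xi_1\to\xi_2\cong\xi_1^*$. This map is skew-symmetric because $\xi_3$ is isotropic. That is impossible for odd $n$, and Step 2 follows.

By Step 2, the series in Step 1 is at most a constant times $\sum_ke^{-(n-1)ck}$, which is finite. This contradiction proves Theorem D. ∎

## 7. Proof of the Main Theorem

Let $\mathfrak g$ be simple, let $\mathfrak h\ne\mathfrak g$, and let $H$ be noncompact. Suppose that $G/H$ has a compact quotient. By the Calabi–Markus phenomenon and Theorem A,
$$\operatorname{rank}_{\mathbb R}\mathfrak h<\operatorname{rank}_{\mathbb R}\mathfrak g\qquad\text{and}\qquad\operatorname{rank}_{\mathbb R}\mathfrak h^a<\operatorname{rank}_{\mathbb R}\mathfrak g. \tag{5}$$

The bundle $N'=K\times_{K_H}\mathfrak p_h$ is the normal bundle for the associated pair, and $N\oplus N'\cong X\times\mathfrak p$. So Theorem B gives $p_1(N)=p_1(N')=0$ rationally. Both this condition and (5) are symmetric in $\mathfrak h$ and $\mathfrak h^a$.

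**Lemma 5.** *Suppose that $\mathfrak k$ is semisimple and $p_1(N')=0$. Then the quadratic form $b(T)=-\operatorname{tr}((\operatorname{ad}T)^2|_{\mathfrak p_h})$ on $\mathfrak k_H$ is the restriction of an invariant quadratic form on $\mathfrak k$.*

*Proof.* Up to a nonzero constant, $p_1(N')$ is the Chern–Weil image of $b$. By H. Cartan's theorem [GHV], the kernel of the Chern–Weil map of $K\to K/K_H$ is the ideal generated by restrictions of invariant polynomials of positive degree on $\mathfrak k$. A semisimple $\mathfrak k$ has no linear invariants. ∎

We now go through Berger's classification, which includes the associated pairs [Be]; see also [OS].

### 7.1. Classical algebras

Comparing real ranks (cf. [To, Table 4]), a classical pair satisfying (5) is either an indefinite Grassmannian or, up to association, one of the following.

1. $(\mathfrak{so}(p+q,\mathbb C),\mathfrak{so}(p,q))$, $(\mathfrak{so}^*(2p+2q),\mathfrak u(p,q))$, $(\mathfrak{sl}(2p,\mathbb C),\mathfrak{sp}(p,\mathbb C))$, $(\mathfrak{so}(2p,2q),\mathfrak u(p,q))$ or $(\mathfrak{su}(2p,2q),\mathfrak{sp}(p,q))$.
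2. $(\mathfrak{sp}(2n,\mathbb R),\mathfrak{sp}(n,\mathbb C))$, which is its own associated pair.
3. $(\mathfrak{sl}(2n,\mathbb R),\mathfrak{sp}(n,\mathbb R))$ with $n\ge3$. The case $n=2$ is a Grassmannian of $\mathfrak{so}(3,3)$.

In case 1, (K2) leaves only pairs in the table of the Main Theorem. Here we use that both surviving pairs in $\mathfrak{so}^*(8)$ are isomorphic to $(\mathfrak{so}(6,2),\mathfrak u(3,1))$.

Case 2 is excluded by [Mo, Table 1].

In case 3, $\mathfrak k=\mathfrak{so}(2n)$ is simple, $\mathfrak k_H=\mathfrak u(n)$ and $\mathfrak p_h=S^2\mathbb C^n$. On the diagonal torus,
$$\tfrac12b=\sum_{i\le j}(t_i+t_j)^2=(n+2)\sum t_i^2+\Big(\sum t_i\Big)^2.$$
This is not a multiple of $\sum t_i^2$, contradicting Lemma 5.

Now consider the Grassmannians over $\mathbb F=\mathbb R,\mathbb C,\mathbb H$. Here $\mathfrak h$ is the stabilizer of an orthogonal splitting
$$\mathbb F^{a+b,\,c+d}=\mathbb F^{a,c}\oplus\mathbb F^{b,d},$$
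and $\mathfrak h^a$ is obtained by exchanging $c$ and $d$. Condition (5) reads
$$(a-c)(b-d)<0,\qquad (a-d)(b-c)<0.$$
Exchanging the summands or changing the sign of the form, we may assume that $a$ is the largest of the four numbers. Then $a>\max(c,d)$ and $\min(c,d)>b$.

Pull $N$ back to the Grassmannian of splittings $\mathbb F^{c+d}=Q\oplus Q'$ with $\dim Q=c$, taking it oriented if $\mathbb F=\mathbb R$. As a real bundle, $N$ becomes $Q'^{\oplus a}\oplus Q^{\oplus b}$. Its first Pontryagin class is $(a-b)\,p_1(Q')$.

The class $p_1(Q')=-p_1(Q)$ is nonzero in each of these cases:

- $\mathbb F=\mathbb H$, by restriction to $\mathbb HP^1$;
- $\mathbb F=\mathbb C$ and $c+d\ge3$, by restriction to $\mathbb CP^2$;
- $\mathbb F=\mathbb R$ and $c,d\ge2$, by restriction to the Grassmannian $S^2\times S^2$ of oriented planes in $\mathbb R^4$, where $p_1(Q)=e(Q)^2\ne0$.

Hence $\min(c,d)=1$ and $b=0$. Three possibilities remain.

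*First, $\mathbb F=\mathbb C$ and $c=d=1$.* By (K3), $a$ is even, so the pair is in the table.

*Second, $\mathbb F=\mathbb R$, $c=1$ and $d\ge2$.* Theorem C with $n=d+1$ gives $a\le4$, and (K3) gives $4\mid a$. So $(a,n)=(4,3)$ or $(4,4)$, and the pair is in the table.

*Third, $\mathbb F=\mathbb R$ and $d=1$.* The space is $\mathbf H^{a,c}$, and $2^{\nu(c)}\mid a$ by (K3). If $c=1$ or $3$, it is in the table. For other $c$, the value $a=c+1$ forces $(a,c)=(8,7)$, which is in the table. The value $a=c+2$ is excluded by Theorem D. All other values lie in $(*)$.

### 7.2. Exceptional algebras

If $\mathfrak g$ is complex, then $\{\mathfrak h,\mathfrak h^a\}=\{\mathfrak g_0,(\mathfrak k_0)_{\mathbb C}\}$, where $\mathfrak g_0$ is a real form with maximal compact subalgebra $\mathfrak k_0$. Condition (5) says that $\mathfrak g_0$ is not split and that $\operatorname{rank}\mathfrak k_0<\operatorname{rank}\mathfrak g_0$. The only exceptional solution is $\mathfrak g_0=\mathfrak e_{6(-26)}$.

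For the other exceptional algebras, the following table lists all proper noncompact symmetric subalgebras. An arrow joins associated subalgebras, and an entry without an arrow is self-associated. We write $\mathfrak t=\mathfrak{so}(2)$ and $\mathfrak s=\mathfrak{sl}(2,\mathbb R)$.

| $\mathfrak g$ | First member has full real rank | Satisfies (5) |
|---|---|---|
| $\mathfrak g_{2(2)}$ | $\mathfrak s+\mathfrak s$ | |
| $\mathfrak f_{4(4)}$ | $\mathfrak{sp}(3,\mathbb R)+\mathfrak s$; $\mathfrak{so}(5,4)\leftrightarrow\mathfrak{sp}(2,1)+\mathfrak{su}(2)$ | |
| $\mathfrak f_{4(-20)}$ | $\mathfrak{so}(8,1)$; $\mathfrak{sp}(2,1)+\mathfrak{su}(2)$ | |
| $\mathfrak e_{6(6)}$ | $\mathfrak{sl}(6,\mathbb R)+\mathfrak s\leftrightarrow\mathfrak{sp}(4,\mathbb R)$; $\mathfrak{so}(5,5)+\mathbb R\leftrightarrow\mathfrak{sp}(2,2)$ | $\mathfrak{su}^*(6)+\mathfrak{su}(2)\leftrightarrow\mathfrak f_{4(4)}$ |
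| $\mathfrak e_{6(2)}$ | $\mathfrak{sp}(4,\mathbb R)$; $\mathfrak{su}(3,3)+\mathfrak s$; $\mathfrak f_{4(4)}\leftrightarrow\mathfrak{sp}(3,1)$; $\mathfrak{so}(6,4)+\mathfrak t\leftrightarrow\mathfrak{su}(4,2)+\mathfrak{su}(2)$ | $\mathfrak{so}^*(10)+\mathfrak t$ |
| $\mathfrak e_{6(-14)}$ | $\mathfrak{sp}(2,2)$; $\mathfrak{so}(8,2)+\mathfrak t$; $\mathfrak{su}(4,2)+\mathfrak{su}(2)$; $\mathfrak{so}^*(10)+\mathfrak t\leftrightarrow\mathfrak{su}(5,1)+\mathfrak s$ | $\mathfrak f_{4(-20)}$ |
| $\mathfrak e_{6(-26)}$ | $\mathfrak{so}(9,1)+\mathbb R\leftrightarrow\mathfrak f_{4(-20)}$; $\mathfrak{su}^*(6)+\mathfrak{su}(2)\leftrightarrow\mathfrak{sp}(3,1)$ | |
| $\mathfrak e_{7(7)}$ | $\mathfrak{sl}(8,\mathbb R)$; $\mathfrak e_{6(6)}+\mathbb R\leftrightarrow\mathfrak{su}^*(8)$; $\mathfrak{so}(6,6)+\mathfrak s\leftrightarrow\mathfrak{su}(4,4)$ | $\mathfrak{so}^*(12)+\mathfrak{su}(2)\leftrightarrow\mathfrak e_{6(2)}+\mathfrak t$ |
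| $\mathfrak e_{7(-5)}$ | $\mathfrak{su}(4,4)$; $\mathfrak{so}(8,4)+\mathfrak{su}(2)$; $\mathfrak{so}^*(12)+\mathfrak s$; $\mathfrak e_{6(2)}+\mathfrak t\leftrightarrow\mathfrak{su}(6,2)$ | $\mathfrak e_{6(-14)}+\mathfrak t$ |
| $\mathfrak e_{7(-25)}$ | $\mathfrak e_{6(-26)}+\mathbb R$; $\mathfrak{su}^*(8)$; $\mathfrak{so}(10,2)+\mathfrak s\leftrightarrow\mathfrak e_{6(-14)}+\mathfrak t$; $\mathfrak{so}^*(12)+\mathfrak{su}(2)\leftrightarrow\mathfrak{su}(6,2)$ | |
| $\mathfrak e_{8(8)}$ | $\mathfrak{so}(8,8)$; $\mathfrak e_{7(7)}+\mathfrak s\leftrightarrow\mathfrak{so}^*(16)$ | $\mathfrak e_{7(-5)}+\mathfrak{su}(2)$ |
| $\mathfrak e_{8(-24)}$ | $\mathfrak{so}^*(16)$; $\mathfrak e_{7(-25)}+\mathfrak s$; $\mathfrak{so}(12,4)\leftrightarrow\mathfrak e_{7(-5)}+\mathfrak{su}(2)$ | |

Up to association, seven cases remain: the six in the last column and the complex one.

**The cases $\mathfrak e_{6(6)},\ \mathfrak e_{7(7)},\ \mathfrak e_{8(8)},\ \mathfrak e_{6(2)},\ \mathfrak e_{7(-5)}$.** In this order, $\mathfrak k$ is
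$$\mathfrak{sp}(4),\qquad\mathfrak{su}(8),\qquad\mathfrak{so}(16),\qquad\mathfrak{su}(6)\oplus\mathfrak{su}(2),\qquad\mathfrak{so}(12)\oplus\mathfrak{su}(2).$$
The vanishing of $p_1$ is symmetric under association, so we may take $\mathfrak h$ to be the member listed first in the last column. It is the sum of a noncompact simple ideal and a compact ideal $\mathfrak c=\mathfrak{su}(2)$ or $\mathfrak t$. The kernel of the form $b$ is exactly $\mathfrak c$.

The simple ideals $\mathfrak k_i$ of $\mathfrak k$ are pairwise nonisomorphic, so $\sigma$ preserves each of them. By Lemma 5, $\mathfrak c$ is a sum of some of the algebras $\mathfrak k_H\cap\mathfrak k_i$. This is impossible when $\mathfrak k$ is simple, since $0\ne\mathfrak c\ne\mathfrak k_H$.

In the last two cases $\dim\mathfrak c=1$. The fixed algebra of an involution of $\mathfrak k_1=\mathfrak{su}(6)$ or $\mathfrak{so}(12)$ has dimension greater than $1$. So $\mathfrak c$ lies in the ideal $\mathfrak{su}(2)$, and it commutes with $\mathfrak k_1\cap\mathfrak q$. This space is nonzero, since $\dim\mathfrak k_1>\dim\mathfrak k_H$.

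But $\mathfrak q_{\mathbb C}$ is $\mathbf{16}\oplus\overline{\mathbf{16}}$ or $\mathbf{27}\oplus\overline{\mathbf{27}}$, and $\mathfrak c$ acts on each summand by a nonzero character. This is a contradiction.

**The cases $\mathfrak e_{6(-14)}$ and $\mathfrak e_{6,\mathbb C}$.** Here $(\mathfrak k,\mathfrak k_H)$ is $(\mathfrak{so}(10)\oplus\mathfrak t,\mathfrak{so}(9))$ or $(\mathfrak e_6,\mathfrak f_4)$. Both contain $(\mathfrak{so}(10),\mathfrak{so}(9))$, which gives a map
$$S^9=\mathrm{Spin}(10)/\mathrm{Spin}(9)\to X.$$
Let $\Sigma$ be the real $16$-dimensional spin module of $\mathrm{Spin}(9)$. In the first case $\mathfrak p_q\cong\Sigma$. In the second, $\mathfrak p_q$ is either $\mathfrak f_4=\mathfrak{so}(9)\oplus\Sigma$ or $\mathfrak e_6/\mathfrak f_4=\mathbb R\oplus\mathbb R^9\oplus\Sigma$.

The modules $\mathbb R^9$ and $\mathfrak{so}(9)$ give stably trivial bundles over $S^9$, because $\mathbb R^9\oplus\mathbb R$ and $\mathfrak{so}(9)\oplus\mathbb R^9$ extend to $\mathrm{Spin}(10)$. So the pullback of $N$ is stably equivalent to $\mathrm{Spin}(10)\times_{\mathrm{Spin}(9)}\Sigma$.

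The clutching map $S^8\to\mathrm{SO}(16)$ of this bundle is given by Clifford multiplication on the irreducible module. It generates $\pi_8(\mathrm{SO})=\mathbb Z/2$, by Atiyah–Bott–Shapiro [ABS]. The stable $J$-homomorphism is injective on $\pi_8(\mathrm{SO})$, by Adams [Ad, Thm. 1.1]. Hence the sphere bundle of $N$ is not fibre-homotopically trivial, contradicting (K1).

This completes the proof of the Main Theorem. ∎

## References

[Ad] J. F. Adams, *On the groups $J(X)$ IV*, Topology 5 (1966), 21–71.

[ABS] M. F. Atiyah, R. Bott, A. Shapiro, *Clifford modules*, Topology 3, suppl. 1 (1964), 3–38.

[Be] M. Berger, *Les espaces symétriques non compacts*, Ann. Sci. École Norm. Sup. 74 (1957).

[CF] T. A. Chapman, S. Ferry, *Approximating homotopy equivalences by homeomorphisms*, Amer. J. Math. 101 (1979), 583–607.

[FW] S. Ferry, S. Weinberger, *Curvature, tangentiality, and controlled topology*, Invent. Math. 105 (1991), 401–414.

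[GHV] W. Greub, S. Halperin, R. Vanstone, *Connections, Curvature, and Cohomology III*, Academic Press, 1976.

[KLP] M. Kapovich, B. Leeb, J. Porti, *A Morse Lemma for quasigeodesics in symmetric spaces and euclidean buildings*, Geom. Topol. 22 (2018); arXiv:1411.4176.

[KMT] F. Kassel, Y. Morita, N. Tholozan, *Compact quotients of homogeneous spaces and homotopy theory of sphere bundles*, arXiv:2601.05857.

[KT] F. Kassel, N. Tholozan, *Sharpness of proper and cocompact actions on reductive homogeneous spaces*, arXiv:2410.08179.

[Ko] T. Kobayashi, *Proper action on a homogeneous space of reductive type*, Math. Ann. 285 (1989), 249–263.

[KY] T. Kobayashi, T. Yoshino, *Compact Clifford–Klein forms of symmetric spaces – revisited*, Pure Appl. Math. Q. 1 (2005); arXiv:math/0509543.

[Mo] Y. Morita, *Semisimple symmetric spaces that do not model any compact manifold*, arXiv:1811.01495.

[No] S. P. Novikov, *Topological invariance of rational Pontrjagin classes*, Dokl. Akad. Nauk SSSR 163 (1965), 298–300.

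[OS] T. Oshima, J. Sekiguchi, *The restricted root system of a semisimple symmetric pair*, Adv. Stud. Pure Math. 4 (1984), 433–497.

[To] K. Tojo, *Obstructions to the existence of compact Clifford–Klein forms for tangential symmetric spaces*, arXiv:2106.03250.
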